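\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\gep}{\varepsilon}
\newcommand{\rv}{\mathrm v}
\newcommand{\re}{\mathrm e}
\newcommand{\ri}{\mathrm i}
\newcommand{\sv}{\mathsf v}
\newcommand{\se}{\mathsf e}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}

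\title[Condensation in unlabelled planar graphs]{The condensation transition for unlabelled planar graphs with a given number of edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the asymptotic number of unlabelled planar graphs with $n$ vertices and $m$ edges, and the structure of a typical one, whenever $m$ and $3n-m$ tend to infinity. In contrast with the labelled case, nothing happens at $m=n/2$ or at $m=n$. There is a single transition, at $m=\mu_c n$ for a constant $\mu_c\in(1,3)$, with a Gaussian window of width $\sqrt n$. Below the transition almost all edges gather in one component of density exactly $\mu_c$, and the vertices in excess stay isolated. Above it the graph is connected with probability bounded away from zero. At every density there is exactly one macroscopic $3$-connected component. The proof adapts the big-jump analysis of bivariate renewals that Berger, Giacomin and Khatib developed for DNA melting.
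\end{abstract}

\maketitle

\section{Introduction}

Much is known about labelled planar graphs with $n$ vertices and $m$ edges. Their growth rate for constant $m/n$ was studied in \cite{GMSW}, and Gim\'enez and Noy \cite{GN} obtained an asymptotic formula for constant $m/n\in(1,3)$. Kang and {\L}uczak \cite{KL} found two critical periods in the evolution of a uniform such graph. A giant component is born at $m\approx n/2$, and it covers almost all vertices from $m\approx n$ on.

Counting planar graphs up to isomorphism is a classical problem, already described as long-standing by Liskovets and Walsh \cite{LW}. It does not reduce to the labelled one, since typical planar graphs have exponentially many automorphisms. Asymptotic formulas are available for $3$-connected planar graphs \cite{BW85,BW88}, for subcritical classes such as series-parallel graphs \cite{DFKKR} and, by recent work of Stufler \cite{S26}, for cubic planar graphs. For unrestricted planar graphs the literature offers exponential bounds \cite{BGHPS}. We know of no ratio $m/n\in(0,3)$ for which their number, or the shape of a typical one, has been determined. Without the planarity constraint the corresponding question goes back to Wright \cite{Wr}.

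In this work we answer both questions for all $m$ such that $m\to\infty$ and $3n-m\to\infty$, and we find a phase transition that has no labelled counterpart. The guiding idea comes from the study of the generalized Poland--Scheraga model by Berger, Giacomin and Khatib \cite{BGK}. There, two constraints are imposed by exponential tilts until one of the tilts reaches the boundary of its domain. The excess that remains is then carried by a single big jump, or it is left unbound. Both mechanisms occur here, the first as a giant $3$-connected component and the second as a cloud of isolated vertices.

\subsection{The model and some basic facts}

Graphs are finite, simple, planar and taken up to isomorphism. We write $\rv(G)$ and $\re(G)$ for the numbers of vertices and edges of $G$. Let $u_{n,m}$ be the number of graphs with $n$ vertices and $m$ edges. Among them, $c_{n,m}$ are connected and $u^\circ_{n,m}$ have no isolated vertex.

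We give to $G$ the weight $w(G)=x^{\rv(G)}y^{\re(G)}$, with $x,y>0$, and we let $\rho=\rho(y)$ be the radius of convergence of $x\mapsto\sum c_{n,m}x^ny^m$. It is positive, because there are at most exponentially many graphs. Trees and triangulations have growth rates $2.95\ldots$ and $256/27$ \cite{Ot,Tu}, hence
\begin{equation}\label{eq:half}
\rho(y)\max(y,y^3)\le 1/2 .
\end{equation}
By H\"older's inequality $\theta\mapsto-\log\rho(e^\theta)$ is convex. Its slope lies in $[1,3]$, since $n-1\le m\le3n$ for connected graphs. So $\rho$ is continuous and decreasing, and there is a unique $y_c>0$ with $\rho(y_c)=1$.

\begin{proposition}\label{th:mu}
The function $\rho$ is of class $C^2$. The function $\mu(y):=-y\rho'(y)/\rho(y)$ is an increasing bijection from $(0,\infty)$ to $(1,3)$, and $\tau(y)^2:=y\mu'(y)$ is positive. For every $y_0>0$ we have $3-\mu(y)\asymp\tau(y)^2\asymp1/y$ on $[y_0,\infty)$.
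\end{proposition}

The critical density is $\mu_c:=\mu(y_c)\in(1,3)$. We also set $\tau_c:=\tau(y_c)$.

\subsection{Tilting strategies}

Removing the isolated vertices gives, for every $y$,
\begin{equation}\label{eq:iso}
u_{n,m}\,\rho^ny^m=\sum_{k\ge0}\rho^k\,\big(u^\circ_{n-k,m}\,\rho^{n-k}y^m\big).
\end{equation}
We will see that, for $y\ge y_c$, the bracket is concentrated on $m\approx\mu(y)(n-k)$. Two cases arise.
\begin{enumerate}
\item If $m/n>\mu_c$, we can choose $y>y_c$ with $\mu(y)=m/n$. Then $\rho<1$ and small values of $k$ dominate.
\item If $m/n<\mu_c$, that choice would give $\rho>1$. The tilt has to stop at $y_c$, and $k\approx n-m/\mu_c$ vertices are left over.
\end{enumerate}
The second case is a Bose--Einstein condensation. It is absent for labelled graphs, where $k$ isolated vertices carry a factor $1/k!$. A related accumulation of smallest components, for multisets with a prescribed number of components, is found in \cite{PR}.

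\subsection{Main results I: typical graphs}

By Tutte's theorem, every block of a graph splits canonically along its $2$-cuts into cycles, bonds and $3$-connected graphs, see e.g.\ \cite{CFKS}. We call the $3$-connected pieces the \emph{cores} of the graph.

Let $\mathsf G_{n,m}$ be uniform among the $u_{n,m}$ graphs, and let $\mathsf I$ be its number of isolated vertices. Set
\[
\sigma_m:=\tau_c\sqrt{m/\mu_c},\qquad \lambda:=\frac{m-\mu_cn}{\sigma_m}.
\]
For $y\ge y_c$, let $U(y)$ be the total weight at $x=\rho(y)$ of the graphs without isolated vertices, the empty graph included. We will see that $U$ is finite and continuous, and that $U(y)\to1$ as $y\to\infty$.

\begin{theorem}\label{th:typical}
Assume that $m\to\infty$ and $3n-m\to\infty$.
\begin{enumerate}
\item If $\lambda\to\ell\in[-\infty,\infty)$, set $y=y_c$. Then $\lambda+\mu_c\mathsf I/\sigma_m$ converges in law to a standard Gaussian variable conditioned to exceed $\ell$. In particular $\mathsf I=n-m/\mu_c+O_{\bP}(\sqrt m)$.
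\item If $\lambda\to+\infty$, define $y$ by $\mu(y)=m/n$. Then the total variation distance between the law of $\mathsf I$ and the geometric law $k\mapsto(1-\rho)\rho^k$ tends to $0$, and
\[
\bP(\mathsf G_{n,m}\text{ is connected})\sim\frac{1-\rho(y)}{U(y)} .
\]
\item In both cases all but $O_{\bP}(1)$ of the non-isolated vertices lie in one component. The largest core has $(1+o_{\bP}(1))\,m/(\mu(y)\bar v(y))$ vertices and the second largest has $o_{\bP}(m)$. Here $\bar v$ is the continuous function in \eqref{eq:defmu}, which is bounded on $[y_c,\infty)$.
\end{enumerate}
\end{theorem}

Every admissible sequence $(n,m)$ has a subsequence of type (1) or (2). The case of bounded $3n-m$ is not treated. The constants, $\mu_c$ included, are defined through convergent series, and we have no closed form for them.

\section{Main results II: sharp estimates on the number of graphs}

\subsection{On graphs without isolated vertices}

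The basic estimate is a local limit theorem that is uniform up to the triangulation end of the range.

\begin{theorem}\label{th:llt}
There is a continuous function $\mathsf g:(0,\infty)\to(0,\infty)$ such that, for every $y_0>0$, as $n/y\to\infty$ with $y\ge y_0$ and uniformly in $m$,
\begin{equation}\label{eq:llt}
c_{n,m}\,\rho^ny^m=\frac{\mathsf g(y)}{\sqrt{2\pi}\,\tau\,n^4}
\left(\exp\Big(-\frac{(m-\mu n)^2}{2\tau^2n}\Big)+o(1)\right).
\end{equation}
For $y\ge y_c$ the same holds for $u^\circ_{n,m}$, with $\mathsf g(y)U(y)$ in place of $\mathsf g(y)$.

If moreover $m-\mu n=O(\tau\sqrt n)$, a uniform graph of either class has a core with $(1+o_{\bP}(1))n/\bar v$ vertices. Its other cores have $o_{\bP}(n)$ vertices, and $O_{\bP}(1)$ vertices lie outside the component of the largest core.
\end{theorem}

\subsection{On all planar graphs}

Let $\Phi$ be the standard Gaussian distribution function.

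\begin{theorem}\label{th:count}
Assume that $m\to\infty$ and $3n-m\to\infty$.
\begin{enumerate}
\item If $\lambda$ is bounded above, then
\begin{equation}\label{eq:sparse}
u_{n,m}\sim \mathsf g(y_c)U(y_c)\,\mu_c^{5/2}\;\Phi(-\lambda)\;m^{-7/2}\,y_c^{-m}.
\end{equation}
\item If $\lambda\to+\infty$ and $\mu(y)=m/n$, then $n/y\to\infty$, $(1-\rho)\tau\sqrt n\to\infty$, and
\begin{equation}\label{eq:dense}
u_{n,m}\sim\frac{\mathsf g(y)U(y)}{\sqrt{2\pi}\,\tau(y)\,(1-\rho(y))}\;n^{-4}\,\rho(y)^{-n}\,y^{-m}.
\end{equation}
\end{enumerate}
\end{theorem}

So the entropy $t\mapsto\lim n^{-1}\log u_{n,\lfloor tn\rfloor}$ is linear on $(0,\mu_c]$ and strictly concave on $[\mu_c,3)$. Its second derivative jumps by $-\tau_c^{-2}$ at $\mu_c$. For $n\ge2m$, formula \eqref{eq:sparse} counts the planar graphs with $m$ edges and no isolated vertex.

\subsection{Back to typical graphs}

\begin{proof}[Proof of Theorem~\ref{th:typical}]
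We have $\bP(\mathsf I=k)=u^\circ_{n-k,m}/u_{n,m}$, and we apply Theorem~\ref{th:llt} to the numerator and Theorem~\ref{th:count} to the denominator.

In case (1) put $t=\lambda+\mu_ck/\sigma_m=(m-\mu_c(n-k))/\sigma_m$. For bounded $t$ and $k\ge0$ the ratio is asymptotic to $(\mu_c/\sigma_m)\Phi'(t)/\Phi(-\lambda)$. In case (2) it is asymptotic to $(1-\rho)\rho^k$ for $k=o(\tau\sqrt n)$, and $1/(1-\rho)=o(\tau\sqrt n)$. In both cases the approximating law has total mass $1+o(1)$, which proves the claims on $\mathsf I$. The probability of being connected is $c_{n,m}/u_{n,m}$.

Given $\mathsf I$, the rest of the graph is uniform among the graphs without isolated vertices of its size. Thus (3) follows from the last part of Theorem~\ref{th:llt}.
\end{proof}

\subsection{About the proofs, and plan of the paper}

A graph with a marked core is that core with smaller graphs attached to its vertices and edges. After tilting, these attachments are independent, and the count becomes the probability that a bivariate renewal process visits $(n,m)$. We then follow the scheme of \cite{BGK}. One coordinate fixes the number of steps through the renewal theorem, and the other one is controlled by a limit theorem. Configurations with no big jump are ruled out by a truncated exponential tilt, as in the Fuk--Nagaev inequalities \cite{Na}. Giant cores of labelled planar graphs were analysed in \cite{GNR} and, by big-jump methods, in \cite{S23}. Local large deviations are also the tool of \cite{S26}, where a full classification of symmetries is likewise avoided.

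The main obstacle is to show that the attachments are small, for every $y$, without exact equations for their generating functions. Moments are sums of non-negative terms, so we may overcount symmetric objects when we bound them. This leads to a system of linear \emph{inequalities}, which turns out to be contracting at every density (Lemma~\ref{th:linear}). No cycle index and no numerical computation is needed.

Section~\ref{sec:att} studies the attachments. Theorem~\ref{th:llt} and Proposition~\ref{th:mu} are proved in Section~\ref{sec:llt}, and Theorem~\ref{th:count} in Section~\ref{sec:all}. Two elementary estimates are collected in Appendix~\ref{app}.

From now on $y\ge y_0$ and $\gep:=1/y$. The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $y_0$. Until Section~\ref{sec:mu}, the symbols $\mu$ and $\tau$ denote the quantities in \eqref{eq:defmu} and \eqref{eq:deftau}. We identify them there with those of Proposition~\ref{th:mu}.

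\section{The attachments}\label{sec:att}

\subsection{Known facts on cores}

Let $t_{i,j}$ be the number of rooted $3$-connected planar maps with $i\ge4$ vertices and $j$ edges, so that $3i/2\le j\le3i-6$. Put
\[
R(a,z):=\sum_{i,j}t_{i,j}\,a^{i-2}z^{j-1},\qquad I:=i-1,\qquad J:=j-I .
\]
We use three published results.

\smallskip\noindent
(F1) \cite{MS}, in the form given in \cite[Section 2]{GN}. If $r$ and $s$ are the power series solving $r=az(1+s)^2$ and $s=z(1+r)^2$, then
\[
R=z\Big(\frac1{1+az}+\frac1{1+z}-1-W\Big),\qquad W:=\frac{(1+r)^2(1+s)^2}{(1+r+s)^3}.
\]

\noindent
(F2) \cite{BW88}. As $i\to\infty$, uniformly in $j$,
\[
t_{i,j}\sim\frac1{3^5IJ}\binom{2I}{J+3}\binom{2J}{I+3}.
\]

\noindent
(F3) \cite{BW85}. Among the $3$-connected graphs with $i$ vertices and $j$ edges, the proportion with a non-trivial automorphism tends to $0$ as $i\to\infty$, uniformly in $j$. By Whitney's theorem, the number of all these graphs and the number of asymmetric ones are therefore both $(1+o(1))t_{i,j}/(4j)$.

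\smallskip
The \emph{critical curve} is parametrized by $s>1/3$:
\[
r=\frac{1+s}{3s-1},\qquad z=\frac{(3s-1)^2}{16s},\qquad az=\frac1{(3s-1)(1+s)} .
\]
These values solve the system in (F1). Along the curve $z$ increases from $0$ to $\infty$, $a$ decreases, and $az^3\le27/256$. If $z\ge y_0$ then $r\asymp1$, $s\asymp z$ and $a\asymp z^{-3}$. We set $p:=s/(1+s)$ and $p':=r/(1+r)=1/(4p)$.

\begin{lemma}\label{th:core}
Let $(a,z)$ be on the critical curve, with $z\ge y_0$, and put $\Delta:=J+3-2pI$. Then
\begin{equation}\label{eq:core}
\frac{t_{i,j}}{4j}\,a^iz^j=\mathsf k\,I^{-7/2}\,\bP\big(\Bin(2I,p)=J+3\big)\,\phi_I(\Delta),
\end{equation}
where $0\le\phi_I\le C$, where $\phi_I(\Delta)-e^{-r\Delta^2/(2pI)}\to0$ as $I\to\infty$ uniformly in $\Delta$ and $z$, and
\[
\mathsf k:=\frac{a\sqrt{1+r}}{1944\sqrt{2\pi}\,(rs)^3\,p(1+2p)}\asymp z^{-6}.
\]
\end{lemma}

\begin{proof}
We have $a^iz^j=a(az)^Iz^J$, $az=r/(1+s)^2$ and $z=s/(1+r)^2$. Hence
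\[
\binom{2I}{J+3}\binom{2J}{I+3}(az)^Iz^J
=\frac{\bP(\Bin(2I,p)=J+3)\;\bP(\Bin(2J,p')=I+3)}{(rs)^3}.
\]
Here $p'$ stays in a compact subset of $(0,1)$, and $I+3-2p'J=-2p'\Delta+O(1)$. If $t_{i,j}>0$ then $J\asymp I$, and we apply (F2) and the de Moivre--Laplace theorem to the second binomial. For $|\Delta|\le I^{2/3}$ we have $J\sim2pI$ and $j\sim(1+2p)I$, which gives the stated constant and exponent. For larger $|\Delta|$, both $\phi_I(\Delta)$ and the Gaussian tend to $0$. Finally, if $j<3i/2$ then $\phi_I(\Delta)=0$ and $\Delta\le-cI+O(1)$.
\end{proof}

By \eqref{eq:core}, $R(a,z)$ converges exactly on the set $\Omega$ of points on or below the curve. The series $r$ and $s$ converge on $\Omega$, since they are bounded by any positive solution of their system. On the curve they equal the above parameters. Indeed the convex map $r\mapsto az(1+z(1+r)^2)^2$ has derivative $4pp'=1$ at its fixed point, which is thus unique. Set
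\[
\Psi(a,z):=\frac{az^2}{1+az}+R(a,z)=\frac z{1+z}-zW .
\]
Differentiating the system in (F1) gives
\[
(1+r+s)\,d\log W=-r\,d\log(az)-s\,d\log z .
\]
Therefore, with subscripts for partial derivatives,
\begin{equation}\label{eq:Psi}
a\Psi_a=\frac{zrW}{1+r+s},\qquad \Psi_z=\frac1{(1+z)^2}-\frac W{1+r+s}.
\end{equation}
These identities hold inside $\Omega$ by analyticity, and on the curve by monotone convergence. In particular, on $\Omega$,
\begin{equation}\label{eq:Rsmall}
\Psi\le1\qquad\text{and}\qquad R\le aR_a\le zR_z\le z\Psi_z\le 1/z .
\end{equation}

\subsection{The decomposition}

A \emph{rooted graph} is a connected graph with a distinguished vertex. It is a \emph{branch} if it has an edge and its root is not a cut vertex. A \emph{network} is a connected graph with two ordered poles, which stays planar when the poles are joined, and such that every component left after deleting the poles is adjacent to both of them. Its cores are those of the graph with the poles joined. The three classes are denoted by $\cA$, $\cB$ and $\cD$.

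\emph{Roots and poles are not counted by $\rv$.} With this convention
\begin{equation}\label{eq:ev}
\rv\le\re\le3\rv\ \text{ on }\cA,\qquad \rv+1\le\re\le\max(3\rv,1)\ \text{ on }\cD .
\end{equation}
The block decomposition and the classical decomposition of networks (see \cite{Wa,CFKS}) give the following. Edges of maps and cores are oriented in an arbitrary fixed way.
\begin{enumerate}
\item[(D1)] A rooted graph is a multiset of branches.
\item[(D2)] A network is the parallel composition of an optional edge and of a multiset of elements of $\cS\cup\cH$, not both absent. The classes $\cS$ and $\cH$ are described next, and $\cP$ denotes the class of these multisets.
\item[(D3)] An element of $\cS$ (a series network) consists of an element of $\cN:=\cD\setminus\cS$, then a vertex carrying a rooted graph, then a network.
\item[(D4)] An element of $\cH$ arises from a rooted $3$-connected map. The root edge is deleted and its ends become the poles, the other edges are replaced by networks, and a rooted graph is attached to each other vertex. By Whitney's theorem every element of $\cH$ arises once or twice.
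\item[(D5)] Every branch arises at least once from an edge at the root, a rooted graph attached to the far end of this edge, and an element of $\cP$ parallel to it. To see this, choose any edge at the root.
\item[(D6)] A connected graph with a marked core $K$ arises from $K$ by replacing the edges by networks and attaching rooted graphs to the vertices. It arises exactly once if $K$ is asymmetric.
\end{enumerate}
The cores of the result are those of the pieces, together with the skeleton in (D4) and (D6). Denote the generating function of a class by the corresponding Roman letter, and coefficientwise domination by $\preceq$. Then
\begin{equation}\label{eq:gf}
\begin{gathered}
A=\prod_{G\in\cB}\frac1{1-w(G)},\qquad P=\prod_{G\in\cS\cup\cH}\frac1{1-w(G)},\qquad 1+D=(1+y)P,\\
S=N\cdot xA\cdot D,\qquad \tfrac12R(xA,D)\preceq H\preceq R(xA,D),\qquad B\preceq y\cdot xA\cdot P .
\end{gathered}
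\end{equation}

Marking one or two vertices costs a polynomial factor. So $A$ has radius of convergence $\rho$, and $D$ converges for $x<\rho$. For such $x$ we have $(xA,D)\in\Omega$, because $H<\infty$. Since $xA\ge x$, $D\ge y$ and $xAD^3\le27/256$, both coordinates stay bounded as $x\uparrow\rho$. We mark values at $x=\rho$ by a star, and from now on
\[
a:=\rho A_*,\qquad z:=D_*,\qquad\text{so that }(a,z)\in\Omega\text{ and }y\le N_*=\frac z{1+az}.
\]

By \eqref{eq:half} and \eqref{eq:ev}, every $G\in\cB\cup\cS\cup\cH$ satisfies $w_*(G)\le2^{-\rv(G)}\le1/2$. Thus $\log P_*\le2(S_*+H_*)\le2\Psi\le2$, and $z\asymp y$. Using $az^3\le27/256$, \eqref{eq:Rsmall} and \eqref{eq:gf} we obtain
\begin{equation}\label{eq:orders}
A_*\asymp P_*\asymp1,\quad z\asymp N_*\asymp y,\quad az\le C\gep^2,\quad B_*+S_*+H_*+zR_z\le C\gep .
\end{equation}
For $x\le\rho e^{1/4}$ the same objects satisfy $w\le2/3$ and $w^2\le w_*\,(e^{1/2}/2)^{\rv}$. Hence
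\begin{equation}\label{eq:squares}
\sum_{G\in\cB\cup\cS\cup\cH}\rv(G)^3\,w(G)^2\le C\gep .
\end{equation}

The \emph{Boltzmann law} on a class is the law proportional to $w$. Under it the factors of a product are independent. The multiplicities $\mathsf m_G$ in a multiset are independent too, with $\bP(\mathsf m_G\ge k)=w(G)^k$.

\subsection{A contracting system of inequalities}

For a function $f\ge0$ on a class with generating function $F$, let $F[f]$ be the sum of $w(G)f(G)$ over the class. Set
\[
\|f\|:=A[f]+B[f]+P[f]+S[f]+H[f]+\frac{D[f]}{1+y}.
\]
In the next statement the derivatives of $R$ are evaluated at $(a,z)$.

\begin{lemma}\label{th:linear}
Suppose that six finite non-negative numbers $A[f],\dots,D[f]$ satisfy, for some $\eta\ge0$,
\begin{align}
A[f]&\le A_*B[f]+\eta,\tag{L1}\\
B[f]&\le y\rho\,\big(P_*A[f]+A_*P[f]\big)+\eta,\tag{L2}\\
P[f]&\le P_*\big(S[f]+H[f]\big)+\eta,\tag{L3}\\
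D[f]&\le(1+y)\big(P[f]+\eta\big),\tag{L4}\\
S[f]&\le az\big(D[f]-S[f]\big)+N_*\big(\rho z\,A[f]+a\,D[f]\big)+\eta,\tag{L5}\\
H[f]&\le\rho R_a\,A[f]+R_z\,D[f]+\eta.\tag{L6}
\end{align}
Then $\|f\|\le C\eta$.
\end{lemma}

\begin{proof}
Put $Y=S[f]+H[f]$ and $\alpha=A[f]/A_*$. By (L3) and (L4), $D[f]\le(1+z)(Y+C\eta)$. Solving (L5) for $S[f]$ gives
\[
S[f]\le\frac{az^2}{(1+az)^2}\,\alpha+\Big(1-\frac1{(1+az)^2}\Big)D[f]+\eta .
\]
The two coefficients are $a\partial_a$ and $\partial_z$ of $az^2/(1+az)$. Adding (L6), we get
\[
Y\le a\Psi_a\,\alpha+(1+z)\Psi_z\,Y+C\eta .
\]
By \eqref{eq:Psi},
\[
1-(1+z)\Psi_z=\frac z{1+z}+\frac{(1+z)W}{1+r+s}.
\]
We use the first summand to control $\eta$ and the second to control $\alpha$. This yields
\[
Y\le\frac{zr}{1+z}\,\alpha+C\eta .
\]
Now (L1)--(L3) give $\alpha\le yaP_*(\alpha+Y)+C\eta\le\kappa\alpha+C\eta$, where
\[
\kappa:=\frac{ay}{1+y}\,\big(1+z(1+r)\big).
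\]
The bound $y\le z/(1+az)$ means that $y/(1+y)\le z/(1+z+az)$. Moreover
\[
az^2(1+r)=\frac{rs}{(1+r)(1+s)^2}\le1 .
\]
Therefore
\[
\kappa\le\frac{1+az}{1+z+az}\le1-c .
\]
So $\alpha\le C\eta$. The other five numbers are then bounded by \eqref{eq:orders} and $r\le C$.
\end{proof}

\subsection{Graphs without a giant core}

Given $n$ and $\delta>0$, a core is \emph{giant} if it has at least $\delta n+1$ vertices.

\begin{lemma}\label{th:boot}
\begin{enumerate}
\item At $x=\rho$ we have $\|\rv\|\le C\gep$.
\item The point $(a,z)$ lies on the critical curve.
\item There is $\delta_0=\delta_0(y_0)>0$ such that, for fixed $\delta\le\delta_0$ and $n$ large, uniformly in $y\geq y_0$, the connected graphs with $n$ vertices and no giant core have total weight $w_*$ at most $n^{-10}$. For $y\ge y_c$ the same holds for graphs without isolated vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $L\le\infty$ and $n_0<\infty$. In every class keep only the objects with $\rv\le n_0$ whose cores have at most $L$ vertices, and take $x=\rho e^h$ with $0\le h\le1/4$. All sums are now finite, and $dF/dh=F[\rv]$.

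The identities and upper bounds in \eqref{eq:gf} respect the restriction on cores, with $R$ restricted to $i\le L$. Apply $x\partial_x$ to them. We obtain relations between series with non-negative coefficients, which survive the truncation $\rv\le n_0$ as upper bounds. These bounds are (L1)--(L6) for $f=\rv$, with the current values of $x,A,P,D,N$ in place of the starred ones. The error terms come from the explicit factors $x$ and from repeated elements of multisets.

At $h=0$ the current values are at most the starred ones, and the errors are at most $C\gep$ by \eqref{eq:orders} and \eqref{eq:squares}. Lemma~\ref{th:linear} gives $\|\rv\|\le C_1\gep$. Taking $L=\infty$ and $n_0\to\infty$ proves (1).

Now let $C_2:=C_1/y_0+1$ and suppose that $\|\rv\|\le C_2$ on $[0,h]$. Then each of $x,A,P,D,N$ is at most $e^{Ch}$ times its starred value; for $N$ we use $N[\rv]\le D[\rv]$ and $N_*\ge y$. So the monomial of index $(i,j)$ in $R(xA,D)$ has grown by a factor at most $e^{C_0hi}$, for some constant $C_0$. Define
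\[
\Theta_L(h):=\sum_{i\le L}\sum_j i\,t_{i,j}\,a^{i-2}z^{j-1}\big(e^{C_0hi}-1\big).
\]
By \eqref{eq:orders}, restoring the starred coefficients increases the error by at most $C(h+\Theta_L(h))$. Hence there is $c_0\in(0,1/4]$ such that $h+\Theta_L(h)\le c_0$ implies $\|\rv\|\le C_2-1/2$ at $h$. Since $\|\rv\|$ is continuous in $h$ and $\Theta_L$ is increasing, the supposition holds for all these $h$. Letting $n_0\to\infty$, we conclude that
\begin{equation}\label{eq:tilt}
h+\Theta_L(h)\le c_0\quad\Longrightarrow\quad
\sum_{G\in\cA:\text{ cores}\le L}w_*(G)\,e^{h\rv(G)}\le C .
\end{equation}

If $(a,z)$ were strictly below the curve, $\Theta_\infty(h)$ would tend to $0$ with $h$. Then $A$ would converge beyond $\rho$. This contradiction proves (2).

By (2) and Lemma~\ref{th:core},
\begin{equation}\label{eq:Rweights}
t_{i,j}\,a^{i-2}z^{j-1}\le C\gep\,i^{-5/2}\,\bP\big(\Bin(2I,p)=J+3\big).
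\end{equation}
Take $L=\lceil\delta n\rceil$ and $h=(\log L)/(4C_0L)$. Then $\Theta_L(h)\le ChL^{1/4}\sum_{i\le L}i^{-1/2}\to0$. By \eqref{eq:tilt}, the weight in (3) for connected graphs is at most $Ce^{-hn}$. This is less than $n^{-10}$ if $\delta$ is small and $n$ is large.

If $y\ge y_c$ then $\rho\le1$. So a connected graph with at least two vertices has $w_*\le1/2$ and $w_*e^{h\rv}\le e^{1/2}/2$. The tilted weight of all multisets of such graphs with cores of at most $L$ vertices is then bounded as well, and we conclude in the same way.
\end{proof}

\subsection{The renewal increment and its moments}

Lemma~\ref{th:core} suggests growing the core by one vertex and $1+\Bin(2,p)$ edges at a time. Accordingly, a \emph{step} consists of one vertex, one rooted graph and $1+b$ networks. Here $b\sim\Bin(2,p)$, and the attachments are independent Boltzmann objects at $x=\rho$. Let $\sv\ge1$ and $\se\ge1$ be the total numbers of vertices and edges in a step. Define
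\begin{equation}\label{eq:defmu}
\bar v:=\bE\sv,\qquad\mu:=\frac{\bE\se}{\bar v},\qquad\zeta:=\se-\mu\sv .
\end{equation}

\begin{lemma}\label{th:mom}
We have
\[
3-\mu\asymp\gep,\qquad\bE\sv^{5/4}\le C,\qquad\bE\zeta^2+\bE|\zeta|^{5/2}\le C\gep,\qquad\bP(\sv=1)\ge c .
\]
Given $\sv=1$, we have $\se=1+b$, and $b$ is binomial with variance at least $c\gep$. The quantities $a$, $z$, $\bar v$, $\mu$ and the covariance matrix of $(\zeta,b)$ are continuous in $y$.
\end{lemma}

\begin{proof}
By \eqref{eq:ev}, $\sv\le\se\le3\sv$ and $2-b\le3\sv-\se\le2-b+2(\sv-1)$. We have $1-p\asymp\gep$, and $\bE[\sv-1]\le C\gep$ by Lemma~\ref{th:boot}(1). So $3-\mu\asymp\gep$.

The event $\sv=1$ says that the rooted graph is trivial and that all networks are single edges. Its probability is at least $(y/z)^3/A_*\ge c$. Given this event, $b\sim\Bin(2,\tilde p)$ with $\tilde p/(1-\tilde p)=sy/z\asymp y$.

For the moments, work first at $x\in[\rho/2,\rho)$, where they are all finite. Define $\mu_x\in[1,3]$ as in \eqref{eq:defmu}, with attachments sampled at $x$ and with $p$ unchanged. Put $\chi=\re-\mu_x\rv$ on $\cA$, $\cB$, $\cP$, and $\chi=\re-1-\mu_x\rv$ on networks. Then $|\chi|\le2\rv$. We show that
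\begin{equation}\label{eq:three}
\|f\|\le C\gep\quad\text{successively for }f=\rv^{5/4},\ \chi^2,\ |\chi|^{5/2}.
\end{equation}

In each of (D1)--(D5), under the Boltzmann law of the pieces, $\rv$ and $\chi$ are a constant plus a sum of independent terms. Lemma~\ref{th:ros} bounds the mean of $f$ by the sum of the corresponding means of the terms, plus a remainder. The remainder involves only lower moments, which are already under control. The overcounting in (D4) and (D5) is harmless because $f\ge0$, and generating functions at $x$ are at most their starred values. So we obtain (L1)--(L6), and it remains to check that $\eta=C\gep$ is admissible.

\emph{Multisets, (L1) and (L3).} The term of $G$ is $\mathsf m_G\rv(G)$ or $\mathsf m_G\chi(G)$, the latter with $\chi(G)+1$ in place of $\chi(G)$ in the case of $\cP$. We have $\bE\,\mathsf m_G^q=w(G)+O(w(G)^2)$ for $1\le q\le5/2$, and the second part contributes $O(\gep)$ by \eqref{eq:squares}. The shift by $1$ and the remainders contribute $O(\gep)$, by \eqref{eq:orders} and the bounds on lower moments.

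\emph{Products, (L2) and (L5).} There are at most three terms, so the remainder is $O(1)$. It is multiplied by the total weight of the product, which is $O(\gep)$.

\emph{The optional edge, (L4).} If the edge is absent, $\chi$ is shifted by $-1$. This costs $O(1)=(1+y)\,O(\gep)$.

\emph{Cores, (L6).} For a skeleton with $i$ vertices and $j$ edges there are $O(i)$ terms, and the mean of $\rv$ is $O(i)$. Let $\bar\chi_A$ and $\bar\chi_D$ be the Boltzmann means of $\chi$ on $\cA$ and $\cD$. The definition of $\mu_x$ reads $\bar\chi_A-\mu_x+(1+2p)(1+\bar\chi_D)=0$. Hence the mean of $\chi$ is
\[
i(\bar\chi_A-\mu_x)+j(1+\bar\chi_D)+O(1)=(1+\bar\chi_D)\Delta+O(1).
\]
For all three functions $f$ the remainder is thus $O((i+\Delta^2)^{5/4})$. By \eqref{eq:Rweights} its total contribution is at most $C\gep\sum_ii^{-5/2}i^{5/4}\le C\gep$.

Lemma~\ref{th:linear} now gives \eqref{eq:three}. As $x\uparrow\rho$ we have $\mu_x\to\mu$, so by Fatou's lemma \eqref{eq:three} also holds at $x=\rho$. The variable $\zeta$ is the sum of $1+b-\mu$ and of the values of $\chi$ on at most four attachments. Since $3-\mu$ and $\bP(b\ne2)$ are $O(\gep)$, the moment bounds follow.

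Finally, each weight $w_*(G)$ is continuous in $y$. The moment bounds give uniform integrability, and hence the continuity claims.
\end{proof}

\section{Graphs without isolated vertices: proof of Theorem~\ref{th:llt}}\label{sec:llt}

We treat both classes together. For connected graphs let $U=1$ and let $\mathsf U$ be the empty graph. Otherwise $y\ge y_c$, $U=U(y)$, and $\mathsf U$ is a Boltzmann graph without isolated vertices at $x=\rho$. Its possible components have $w_*\le1/2$, and $\sum w_*\rv\le C\rho$ over them by Lemma~\ref{th:boot}(1). So $1\le U\le e^{C\rho}$, $U$ is continuous in $y$, and $\bE\rv(\mathsf U)\le C$.

Fix $\delta\le\delta_0$ such that $\delta\bar v\le1/2$ for all $y\geq y_0$. Constants may now depend on $\delta$. All limits are taken along a sequence with $\gep n\to\infty$.

\subsection{The renewal representation}

Consider independent steps numbered $0,1,2,\dots$, as follows.
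\begin{itemize}
\item Step $0$ consists of a vertex, a rooted graph and $\mathsf U$.
\item Steps $l=1,2,3$ are as in \eqref{eq:defmu}, but with $b_l$ networks instead of $1+b_l$.
\item Steps $l\ge4$ are exactly as in \eqref{eq:defmu}.
\end{itemize}
Let $V_I$ and $M_I$ be the numbers of vertices and edges in steps $0,\dots,I$, and put $\Delta_I=\sum_{l=1}^I(b_l-2p)$. For $I\ge3$ these steps contain $I+1$ rooted graphs and $I-3+\sum_{l\le I}b_l$ networks. The probability that the latter number equals $j$ is the binomial factor in \eqref{eq:core}.

The sequence $V_I$ is strictly increasing. Let $\Hit$ be the event that $V_\nu=n$ for some, necessarily unique, $\nu\ge\delta n$.

Call \emph{configuration} a giant core $K$, a choice of attachments as in (D6), and a choice of the other components, with $n$ vertices and $m$ edges in total. By Lemma~\ref{th:core} and (F3), the total weight of the configurations is
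\begin{equation}\label{eq:Z}
Z=(1+o(1))\,\mathsf k\,U\;\bE\big[\nu^{-7/2}\phi_\nu(\Delta_\nu)\,;\,\Hit,\ M_\nu=m\big].
\end{equation}
The same formula holds if only asymmetric $K$ are allowed.

Let $\cG$ be generated by step $0$ and by the numbers of vertices of all the steps. Then $\Hit$ and $\nu$ are $\cG$-measurable, and the steps are independent given $\cG$. Outside a $\cG$-measurable event of probability $e^{-cn}$, at least $cn$ of the steps $4\le l\le\delta n$ have a single vertex. By Lemma~\ref{th:mom} we then have, on $\Hit$,
\begin{equation}\label{eq:char}
\Big|\bE\big[e^{\ri\theta M_\nu+\ri\omega\Delta_\nu}\,\big|\,\cG\big]\Big|\le e^{-c\gep n(\theta+\omega)^2}\qquad\text{for }|\theta+\omega|\le\pi .
\end{equation}
Fourier inversion with $\omega=0$ shows that, for every $\cE\in\cG$ and every $m$,
\begin{equation}\label{eq:anti}
\bP(\cE,\ \Hit,\ M_\nu=m)\le\frac{C\,\bP(\cE)+o(1)}{\sqrt{\gep n}} .
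\end{equation}

\subsection{The main term}

The law of large numbers for $V_I$ holds uniformly, since $\bE\sv^{5/4}\le C$. So for each $\xi>0$ the event $\Hit\cap\{|\nu/n-1/\bar v|>\xi\}$ has vanishing probability. By \eqref{eq:anti} and Lemma~\ref{th:core},
\begin{equation}\label{eq:Z2}
Z=\frac{\mathsf k\,U}{\sqrt{\gep n}}\Big(\frac{\bar v}n\Big)^{7/2}\big(Q+o(1)\big),\qquad
Q:=\sqrt{\gep n}\;\bE\Big[e^{-\frac{r\bar v\Delta_\nu^2}{2pn}}\,;\,\Hit,\ M_\nu=m\Big].
\end{equation}
Write $X_I=M_I-\mu V_I$ and define
\[
\psi_n(\vartheta,\omega):=\bE\Big[\exp\Big(\frac{\ri\vartheta X_\nu}{\sqrt{\gep n}}+\frac{\ri\omega\Delta_\nu}{\sqrt n}\Big)\,;\,\Hit\Big].
\]
Let $\langle\cdot\rangle$ denote the average over a centred Gaussian $\omega$ of variance $r\bar v/p$. Then
\begin{equation}\label{eq:fourier}
Q=\Big\langle\frac1{2\pi}\int_{|\vartheta+\omega\sqrt\gep|\le\pi\sqrt{\gep n}}
e^{-\ri\vartheta(m-\mu n)/\sqrt{\gep n}}\,\psi_n(\vartheta,\omega)\,d\vartheta\Big\rangle .
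\end{equation}
We claim that, for fixed $\vartheta$ and $\omega$,
\begin{equation}\label{eq:clt}
\psi_n(\vartheta,\omega)=\frac1{\bar v}\exp\Big(-\frac1{2\bar v}\Var\Big(\frac{\vartheta\zeta}{\sqrt\gep}+\omega b\Big)\Big)+o(1).
\end{equation}

To prove this, fix a small $\xi>0$ and put $I_0=\lfloor(1-\xi)n/\bar v\rfloor$. With probability tending to one, $\xi n/2\le n-V_{I_0}\le2\xi n$. In that case $\nu-I_0\le2\xi n$ on $\Hit$. By Doob's inequality and Lemma~\ref{th:mom}, replacing $(X_\nu,\Delta_\nu)$ by $(X_{I_0},\Delta_{I_0})$ changes $\psi_n$ by $O(\sqrt\xi)+o(1)$, with a constant depending on $\vartheta$ and $\omega$.

Given the steps up to $I_0$, the probability of $\Hit$ is $1/\bar v+o(1)$ by Lemma~\ref{th:ren}. The first four steps are tight, hence negligible. The central limit theorem applies to $(X_{I_0}/\sqrt{\gep n},\Delta_{I_0}/\sqrt n)$, because the Lyapunov sum of order $5/2$ is $O((\gep n)^{-1/4})$. Letting $\xi\to0$ proves \eqref{eq:clt}.

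By \eqref{eq:char}, $|\psi_n|\le e^{-c(\vartheta+\omega\sqrt\gep)^2}+e^{-cn}$ on the domain of integration. The Gaussian in \eqref{eq:clt} obeys the same bound, as one sees by conditioning on $\sv$. So we may substitute \eqref{eq:clt} in \eqref{eq:fourier}, with an error $o(1)$ uniformly in $m$. Since $\Var(b)=2p(1-p)$, the average over $\omega$ of that Gaussian is $\bar v^{-1}\beta^{-1/2}e^{-\tau^2\vartheta^2/(2\gep)}$, where
\begin{equation}\label{eq:deftau}
\beta:=1+2r(1-p),\qquad\tau^2:=\frac1{\bar v}\Big(\Var(\zeta)-\frac{r\,\Cov(\zeta,b)^2}{p\,\beta}\Big).
\end{equation}
By the Cauchy--Schwarz inequality $\tau^2\ge\Var(\zeta)/(\bar v\beta)$, so $\tau^2\asymp\gep$ by Lemma~\ref{th:mom}. Integrating over $\vartheta$ and returning to \eqref{eq:Z2}, we obtain
\begin{equation}\label{eq:Z3}
Z=\frac{\mathsf g\,U}{\sqrt{2\pi}\,\tau\,n^4}\Big(e^{-\frac{(m-\mu n)^2}{2\tau^2n}}+o(1)\Big),\qquad
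\mathsf g:=\frac{\mathsf k\,\bar v^{5/2}}{\sqrt\beta}\asymp y^{-6}.
\end{equation}
The functions $\mathsf g$ and $\tau$ are continuous, by Lemma~\ref{th:mom}.

\subsection{The remaining terms}

Call a weight \emph{negligible} if it is $o(\mathsf g/(\tau n^4))$, uniformly in $m$. Graphs without a giant core are negligible by Lemma~\ref{th:boot}(3), because $\mathsf g/\tau\asymp y^{-11/2}$ and $y\le n$.

If a configuration has a second giant core, then some step $l\le n$ has at least $\delta n-1$ vertices. This event belongs to $\cG$ and has probability $O(n^{-1/4})$. So these configurations are negligible by \eqref{eq:anti}. Configurations with a symmetric $K$ are negligible by (F3).

By (D6), every graph with a giant core comes from at least one configuration. A graph whose only giant core is asymmetric comes from exactly one. Hence the weight of all graphs is $Z$ up to a negligible term, and \eqref{eq:llt} follows from \eqref{eq:Z3}.

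Suppose now that $m-\mu n=O(\tau\sqrt n)$. Then negligible sets have vanishing probability. So with probability tending to one there is exactly one giant core, and it has $(1/\bar v\pm\xi)n$ vertices. Both $\delta$ and $\xi$ are arbitrarily small. Finally, \eqref{eq:anti} with $\cE=\{\rv(\mathsf U)>T\}$ shows that the other components have more than $T$ vertices with probability at most $C/T+o(1)$. \qed

\subsection{Proof of Proposition~\ref{th:mu}}\label{sec:mu}

Let $\Lambda(\theta)=-\log\rho(e^\theta)$. Taking $m=\lfloor\mu(y)n\rfloor$ in \eqref{eq:llt} gives
\[
\rho(y')^{-1}\ge\rho(y)^{-1}(y'/y)^{\mu(y)}\qquad\text{for all }y'>0 .
\]
So $\mu(y)$ is a subgradient of $\Lambda$ at $\log y$. Since $\mu$ is continuous, $\Lambda$ is $C^1$ with $\Lambda'(\log y)=\mu(y)$, and $\mu$ is non-decreasing.

Let $y'\ne y$ and let $\pm$ be the sign of $y'-y$. Put $m_0=\lfloor\mu(y)n\rfloor$, $m_1=m_0\pm\lfloor\sqrt n\rfloor$ and
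\[
q(t):=\frac{c_{n,m_1}\,t^{m_1}}{c_{n,m_0}\,t^{m_0}},\qquad\text{so that}\qquad\frac{q(y')}{q(y)}=\Big(\frac{y'}y\Big)^{\pm\lfloor\sqrt n\rfloor}.
\]
If $\mu(y')=\mu(y)$, then by \eqref{eq:llt} both $q(y)$ and $q(y')$ have positive finite limits as $n\to\infty$. This is impossible, so $\mu$ is strictly increasing.

Now let $y'\to y$ and choose $n=\lfloor(\mu(y')-\mu(y))^{-2}\rfloor$. Then $m_1=\mu(y')n+o(\sqrt n)$, and \eqref{eq:llt} gives $q(y)\to e^{-1/(2\tau^2)}$ and $q(y')\to e^{1/(2\tau^2)}$. Hence $\log(y'/y)\sim(\mu(y')-\mu(y))/\tau^2$. This means that $y\mu'(y)=\tau(y)^2$, which is continuous and positive.

The estimates $3-\mu\asymp\tau^2\asymp1/y$ were proved above. Finally, $\Lambda(\theta)\ge\theta$ by \eqref{eq:half}, and $\Lambda'\ge1$. This forces $\Lambda'(\theta)\to1$ as $\theta\to-\infty$. \qed

\section{All planar graphs: proof of Theorem~\ref{th:count}}\label{sec:all}

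We take $y_0=y_c$. Note that $u^\circ_{n',m}=0$ unless $m/3\le n'\le2m$.

\subsection{Below and inside the window}

Let $y=y_c$, so that $\rho=1$. By \eqref{eq:iso},
\[
u_{n,m}\,y_c^m=\sum_{n'\le n}u^\circ_{n',m}\,y_c^m .
\]
Fix $T>0$. For the terms with $|m-\mu_cn'|\le T\sigma_m$ we have $n'\sim m/\mu_c$. By Theorem~\ref{th:llt} they form a Riemann sum, equal to
\[
\mathsf g(y_c)U(y_c)\,\mu_c^{5/2}\,m^{-7/2}
\Big(\int_{[-T,T]\cap[\lambda,\infty)}\Phi'(t)\,dt+o(1)\Big).
\]

For the other terms, Lemma~\ref{th:boot}(3) and \eqref{eq:Z} give
\[
u^\circ_{n',m}\,y_c^m\le Cm^{-10}+Cm^{-7/2}\sum_{3\le I\le2m}\bP(V_I=n',\ M_I=m).
\]
The sequence $(M_I)_{I\ge3}$ is strictly increasing, so the events on the right are disjoint as $I$ and $n'$ vary. Therefore the terms with $|m-\mu_cn'|>T\sigma_m$ add up to at most
\[
Cm^{-9}+Cm^{-7/2}\,\bP\Big(\max_{3\le I\le2m}|X_I|>T\sigma_m\Big)\le Cm^{-7/2}\big(T^{-2}+o(1)\big),
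\]
by Kolmogorov's inequality. Let $T\to\infty$. Since $\Phi(-\lambda)$ is bounded away from $0$, we obtain \eqref{eq:sparse}.

\subsection{Above the window}

Let $\mu(y)=m/n$, so that $y>y_c$. By Proposition~\ref{th:mu},
\[
\tau^2n\asymp n/y\asymp3n-m\to\infty .
\]
If $y\le2y_c$, the same proposition gives $1-\rho\asymp\mu-\mu_c\asymp\lambda/\sqrt n$. If $y>2y_c$, then $1-\rho\ge c$. In both cases $(1-\rho)\tau\sqrt n\to\infty$.

The non-zero terms of \eqref{eq:iso} have $n-k\ge m/3\ge n/3$. So by Theorem~\ref{th:llt} every bracket is $O(\mathsf gU/(\tau n^4))$. For $k=o(\tau\sqrt n)$ the bracket is asymptotic to $\mathsf gU/(\sqrt{2\pi}\,\tau n^4)$. These values of $k$ carry all but a vanishing fraction of the sum $\sum_k\rho^k=1/(1-\rho)$. This proves \eqref{eq:dense}. \qed

\appendix

\section{Two elementary estimates}\label{app}

The first lemma consists of standard inequalities of Rosenthal type. What matters for us is that the leading sum has coefficient exactly one.

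\begin{lemma}\label{th:ros}
Let $T=t_0+\sum_kZ_k$, where $t_0$ is a constant and the $Z_k$ are independent, with $\sum_k\bE|Z_k|<\infty$. Then
\begin{align*}
\bE T^{5/4}&\le\sum_k\bE Z_k^{5/4}+(\bE T)^{5/4}\qquad\text{if }t_0\geq0\text{ and all }Z_k\ge0,\\
\bE T^2&\le\sum_k\bE Z_k^2+(\bE T)^2,\\
\bE|T|^{5/2}&\le\sum_k\bE|Z_k|^{5/2}+C\sum_k(\bE Z_k^2)^{5/4}+C(\bE T^2)^{5/4}.
\end{align*}
\end{lemma}

\begin{proof}
For the first inequality write
\[
T^{5/4}\le t_0T^{1/4}+\sum_kZ_k\big(Z_k^{1/4}+(T-Z_k)^{1/4}\big),
\]
and use independence and Jensen's inequality. The second inequality is clear.

For the third, let $\varphi(t)=|t|^{5/2}$. Since $\varphi''$ is subadditive, Taylor's formula gives
\[
\varphi(t+t')\le\varphi(t)+\varphi'(t)t'+\tfrac12\varphi''(t)t'^2+\varphi(t').
\]
Start from $\bE T$ and add the centred variables $Z_k-\bE Z_k$ one at a time. The linear terms have mean zero, and each partial sum has second moment at most $\bE T^2$. Hence
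\[
\bE\varphi(T)\le\sum_k\bE\varphi(Z_k-\bE Z_k)+C(\bE T^2)^{5/4}.
\]
The same Taylor bound, with $t=Z_k$ and $t'=-\bE Z_k$, gives
\[
\bE\varphi(Z_k-\bE Z_k)\le\bE\varphi(Z_k)+C(\bE Z_k^2)^{5/4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{th:ren}
Consider the renewal processes started at $0$ whose increment $\sv\in\{1,2,\dots\}$ satisfies $\bP(\sv=1)\ge c$ and $\bE\sv^{5/4}\le C$. Uniformly over them, the probability of visiting $l$ tends to $1/\bE\sv$ as $l\to\infty$.
\end{lemma}

\begin{proof}
The sequences $(\bP(\sv>k))_{k\ge0}$ form a compact subset of the convolution algebra $\ell^1$. The generating function of such a sequence is $(1-\bE t^{\sv})/(1-t)$, which equals $\bE\sv$ at $t=1$. It has no zero in the closed unit disc, because $\bP(\sv=1)>0$. By Wiener's lemma the sequence is invertible in $\ell^1$. Inversion is continuous, so the inverses form a compact set too. The probability of visiting $l$ is the $l$-th partial sum of the inverse. It therefore converges uniformly to the full sum, which is $1/\bE\sv$.
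\end{proof}

\end{document}
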